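# An asymptotic formula for the fifth moment of Hecke L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an unconditional asymptotic formula for the fifth moment of the central values $L(\frac12,f)$ of level one cusp forms, with harmonic weights. The result holds both for holomorphic forms in the weight aspect and for Maass forms in the spectral aspect. It confirms the seven leading coefficients of the conjectured moment polynomial of degree ten. Previously only an upper bound was known, and it exceeded the expected size by a power unless Selberg's eigenvalue conjecture was assumed.

## 1. Introduction

Let $\mathcal F^+$ be the set of holomorphic Hecke cusp forms for $\Gamma=SL_2(\mathbb Z)$ of all even weights $k$, and put $t_f=(k-1)/2$. Let $\mathcal F^-$ be the set of Hecke–Maass cusp forms for $\Gamma$, with eigenvalues $\frac14+t_f^2$ and $t_f>0$. In both cases put $\kappa_f=t_f/2\pi$. For real $h\in C_c^\infty(0,\infty)$ define the harmonic average
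$$\langle X_f\rangle_h=\frac1{4K}\sum_{f\in\mathcal F^\pm}\frac{h(\kappa_f/K)}{\kappa_f\,L(1,\mathrm{sym}^2f)}\,X_f .$$
It is normalised so that $\langle1\rangle_h\to\int h$ as $K\to\infty$. Throughout, upper signs refer to $\mathcal F^+$ and lower signs to $\mathcal F^-$.

The conjectures of Keating–Snaith [KS], Conrey–Farmer–Keating–Rubinstein–Snaith [CFKRS] and Ivić [Iv] predict that $\langle L(\frac12,f)^r\rangle_h$ is asymptotically a polynomial in $\log K$ of degree $r(r-1)/2$.

To state the prediction for $r=5$, let $\delta(n_1,\dots,n_5)$ be the coefficient of $\lambda_f(1)$ when $\lambda_f(n_1)\cdots\lambda_f(n_5)$ is expanded by the Hecke relations. Put
$$Z(\alpha)=\sum_{n_1,\dots,n_5}\frac{\delta(n_1,\dots,n_5)}{\prod_i n_i^{1/2+\alpha_i}}=\mathcal A(\alpha)\prod_{i<j}\zeta(1+\alpha_i+\alpha_j).$$
The Euler product $\mathcal A$ is holomorphic and bounded for $\Re\alpha_i\ge-\frac15$. Define
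$$\mathcal P(\alpha;\kappa)=\sum_{\substack{\omega\in\{\pm1\}^5\\ \omega_1\cdots\omega_5=1}}\kappa^{\omega\cdot\alpha}\,Z(\omega_1\alpha_1,\dots,\omega_5\alpha_5),\qquad P(X)=\mathcal P(0;e^X).$$
As we recall in §2, the poles cancel, and $P$ is a polynomial of degree $10$ with leading coefficient
$$\frac{16}{4725}\,a_5,\qquad a_5=\prod_p\Big(1-\frac1p\Big)^3\Big(1+\frac3p+\frac1{p^2}\Big).$$

### Previous results

Asymptotic formulas were known up to the fourth moment. For Maass forms see Motohashi [Mo], Ivić [Iv] and Qi [Q]. The holomorphic fourth moment is due to Kuznetsov; see Balkanova–Frolenkov [BF].

For the fifth moment the best result was Khan's bound [Kh]
$$\sum_{f\in\mathcal F^+,\ t_f\le T}L(\tfrac12,f)^5\ll T^{2+2\vartheta+\varepsilon},\qquad \vartheta=\tfrac7{64},$$
where $\vartheta$ is the exponent towards Selberg's eigenvalue conjecture. Humphries and Khan note that the method gives the same bound for Maass forms [HK2], and describe asymptotics beyond the fourth moment as out of reach [HK1, §1.2]. The level aspect results of Kıral–Young [KY], Blomer–Khan [BK] and Yang [Y] are also upper bounds, and lose a power unless the Ramanujan conjecture holds.

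### New results

**Theorem 1.** *For each of the families $\mathcal F^+$ and $\mathcal F^-$, and $K\ge2$,*
$$\langle L(\tfrac12,f)^5\rangle_h=\int_0^\infty h(x)P(\log xK)\,dx+O_h(\log^3K).$$
*More generally, uniformly for $|\Re\alpha_i|\le10^{-4}$ and bounded $\Im\alpha_i$,*
$$\Big\langle\prod_{i=1}^5\kappa_f^{\alpha_i}L(\tfrac12+\alpha_i,f)\Big\rangle_h=\int_0^\infty h(x)\mathcal P(\alpha;xK)\,dx+O_h(\log^3K).$$

**Corollary 2.** *For each family,*
$$\sum_{t_f\le T}\frac{L(\frac12,f)^5}{L(1,\mathrm{sym}^2f)}\sim\frac{8a_5}{4725\,\pi^2}\,T^2(\log T)^{10}.$$
*Moreover $\sum_{t_f\le T}L(\frac12,f)^r\ll T^{2+2(r-5)/7+\varepsilon}$ for $5\le r\le12$. In particular, the fifth moment satisfies the Lindelöf bound unconditionally.*

The first assertion follows by approximating indicator functions, since $L(\frac12,f)\ge0$ [KZ, KaS]. The second follows from $L(1,\mathrm{sym}^2f)\ll t_f^\varepsilon$, Hölder's inequality, and the bound $T^{4+\varepsilon}$ for the twelfth moment [J, HK1].

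Theorem 1 saves a factor $\log^7K$. We do not obtain the conjectured power saving.

### The method

We split each of the five $L$-values into smooth pieces of length $Ke^{-u_i}$, and treat the shortest piece as a twist $\lambda_f(q)$. As in [KY, BK, Kh], the twist becomes the level of a dual spectral sum. Three further steps give the theorem.

1. We write the dual sum as a matrix coefficient of two Poincaré series on $\Gamma_0(N)\backslash SL_2(\mathbb R)$. Lattice counting bounds their norms with only a logarithmic loss. This is in the spirit of [MV] and [GM]. Bounds of logarithmic precision were used to settle another borderline moment in [Li].
2. We identify the last main term using the $D_4$ Weyl group symmetry of the other four pieces.
3. For the Maass family, in a suitable range, the exceptional spectrum contributes a sum of squares. The functional equation of the fifth $L$-function gives a contracting recursion for this sum. The bound so obtained controls the holomorphic family too. The recursion is modelled on the treatment of exceptional eigenvalues on average over the level by Deshouillers and Iwaniec [DI].

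The only spectral gap we use is Selberg's $\lambda_1\ge\frac3{16}$ [Se].

**Conventions.** We write $e(x)=e^{2\pi ix}$ and $|u|=\max_i|u_i|$, and assume $K$ is large. The letter $A$ denotes an arbitrarily large constant, and "negligible" means $O_A(K^{-A})$. The small number $\varepsilon$ may change from line to line. A *weight* is a real function $H$ supported in a fixed compact subset of $(0,\infty)$ with $H^{(j)}\ll_j1$.

## 2. Symmetry and reduction to smooth pieces

Let $W_5$ be the group generated by permutations and even sign changes of five coordinates. Let $W_4$ be the analogous group on the first four.

The function $\mathcal P$ is $W_5$-invariant in $\alpha$. For $|\Re\alpha_i|<\frac15$ it has at most simple poles, along the mirrors $\alpha_i=\pm\alpha_j$ of reflections in $W_5$. It is therefore holomorphic there. Taking the terms of degree zero in $\alpha$ shows that $P$ is a polynomial of degree at most 10.

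The coefficient of $X^{10}$ in $P$ is $\frac12\mathcal A(0)$ times the limit at $\alpha=0$ of
$$\sum_{\omega\in\{\pm1\}^5}\frac{e^{\omega\cdot\alpha}}{\prod_{i<j}(\omega_i\alpha_i+\omega_j\alpha_j)}=\frac{\det\big(\alpha_i^j(e^{\alpha_i}+(-1)^je^{-\alpha_i})\big)}{\det(\alpha_i^{2j})}\qquad(1\le i\le5,\ 0\le j\le4).$$
The limit is $2^5\det\big(1/(2m-j)!\big)_{0\le j,m\le4}=2^{15}\prod_{m=0}^4\frac{m!}{(2m)!}=\frac{32}{4725}$. The Euler factor of $Z$ at $\alpha=0$ is
$$\int_{SU(2)}\det(1-p^{-1/2}g)^{-5}\,dg=(1+3p^{-1}+p^{-2})(1-p^{-1})^{-7},$$
so $\mathcal A(0)=a_5$.

Let $w(x)=e^{-\pi x^2}$, $\hat w(s)=\int w(x)e^{sx}dx=e^{s^2/4\pi}$, and $\xi_f(s)=\kappa_f^sL(\frac12+s,f)$. For real $x$ put
$$A_f(x)=\sum_n\frac{\lambda_f(n)}{\sqrt n}\,w\Big(\log\frac n{\kappa_f}+x\Big)=\frac1{2\pi i}\int_{(0)}\hat w(s)\xi_f(s)e^{-xs}\,ds .$$
For $u\in\mathbb R^5$ define the moment of five pieces and its predicted value:
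$$\mathcal M(K;u)=\Big\langle\prod_{i=1}^5A_f(u_i)\Big\rangle_h,$$
$$\mathcal M^\circ(K;u)=\int h(x)\int_{(i\mathbb R)^5}\prod_i\hat w(\alpha_i)\,e^{-u\cdot\alpha}\,\mathcal P(\alpha;xK)\frac{d\alpha}{(2\pi i)^5}\,dx .$$

**Proposition 3.** *For all $u\in\mathbb R^5$ we have $\mathcal M(K;u)-\mathcal M^\circ(K;u)\ll e^{-|u|/600}\log^3K$.*

Theorem 1 follows on multiplying by $e^{u\cdot\alpha}$, integrating over $u$, and dividing by $\prod\hat w(\alpha_i)$. The rest of the paper proves Proposition 3.

Moving contours gives $A_f(x)\ll K^2e^{-2|x|}$ and $\mathcal M^\circ(K;u)\ll K^{1/2}e^{-|u|/20}$. These bounds prove the proposition when $|u|\ge20\log K$.

The function $\mathcal M^\circ$ is exactly $W_5$-invariant in $u$. For real $y$, the functional equation and Stirling's formula give
$$\xi_f(-iy)=\epsilon_f\,\xi_f(iy)\big(1+O(K^{-2}(1+|y|)^3)\big),\qquad\epsilon_f\in\{1,-1\}.$$
We have the convexity bound $\xi_f(iy)\ll(K+|y|)^{1/2+\varepsilon}$. The spectral large sieve [DI, Theorem 2] gives the standard estimate $\langle|\xi_f(iy)|^4\rangle_{|h|}\ll K^\varepsilon(1+|y|)^{O(1)}$. Hence, uniformly in $u$,
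$$\mathcal M(K;\sigma u)=\mathcal M(K;u)+O(K^{-1})\qquad(\sigma\in W_5).\tag{2.1}$$
It therefore suffices to prove Proposition 3 when
$$20\log K\ge u_5\ge u_1\ge u_2\ge u_3\ge|u_4|.\tag{2.2}$$

In §§3–6 we work in a larger region. Fix $B\ge2$, on which constants may depend, and assume
$$u_1\ge|u_3|-B,\quad u_2\ge|u_4|-B,\quad u_5\ge-B,\quad|u|\le B\log K.\tag{2.3}$$
Let $\mathcal L$ be any number with $\log K\le\mathcal L\le B\log K$. Put
$$N_i=Ke^{-u_i},\qquad Q=N_5,\qquad T=\sqrt{N_3N_4},\qquad w_i(x)=w(\log(x/\kappa)+u_i),$$
where $\kappa\asymp K$ will be a variable of integration. Then $N_1,N_2,Q\ll K$ and $N_1N_2T^2\ll K^4$.

## 3. A twisted second moment

For $\mathcal F^+$ let $\langle\cdot\rangle^*_H=\langle\cdot\rangle_H$. For $\mathcal F^-$ let $\langle X\rangle_H^*$ also include the continuous spectrum term
$$\frac1{2K}\int_0^\infty\frac{H(t/2\pi K)}{t\,|\zeta(1+2it)|^2}X_{E_t}\,dt,\qquad L(s,E_t)=\zeta(s+it)\zeta(s-it).$$
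The fourth and twelfth moments of $\zeta$ [HB] give $\int_0^K|\zeta(\frac12+it)|^{10}dt\ll K^{7/4+\varepsilon}$. The poles of $L(s,E_t)$ contribute negligibly to $A_{E_t}(u_i)$, by the decay of $\hat w$. So including the continuous spectrum changes $\mathcal M(K;u)$ by $O(K^{-1/4+\varepsilon})$.

**Lemma 4.** *For a weight $H$ and $m,n\le K^{O(1)}$,*
$$\langle\lambda_f(m)\lambda_f(n)\rangle^*_H=\delta_{m=n}\int H+\sum_{c\ge1}\frac{S(m,n;c)}c\,J_H\Big(\frac{\sqrt{mn}}c\Big)+O\big(K^{-4+\varepsilon}(mn)^{1/4}\big),$$
*where*
$$J_H(y)=\sqrt{\frac2y}\ \Re\int H\Big(\frac\kappa K\Big)e\Big(2y\pm\frac{\kappa^2}y+\frac18\Big)\frac{d\kappa}K .$$

*Proof.* For $\mathcal F^+$, Petersson's formula [IK, Proposition 14.5] gives a sum of Kloosterman sums with kernel
$$\mathcal J(x)=K^{-1}\sum_{k\text{ even}}i^kH\Big(\frac{k-1}{4\pi K}\Big)J_{k-1}(x),\qquad x=\frac{4\pi\sqrt{mn}}c.$$
As in [ILS, §8], insert
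$$i^kJ_{k-1}(x)=-\frac1\pi\int_{-\pi/2}^{\pi/2}\sin(x\cos v)\cos((k-1)v)\,dv$$
and apply Poisson summation in $k$.

For $\mathcal F^-$, convolve $\pi H(|t|/2\pi K)/(4K|t|)$ with a fixed even function whose Fourier transform is smooth, compactly supported and equal to 1 near 0. The result $\mathfrak h$ is entire and decays rapidly in horizontal strips. On $\mathbb R$ the change, with all its derivatives, is $O((K+|t|)^{-A})$.

Kuznetsov's formula [Mo, Theorem 2.2] then has diagonal term $\pi^{-2}\int_{\mathbb R}t\tanh(\pi t)\mathfrak h(t)dt$ and kernel
$$\mathcal J(x)=\frac{2i}\pi\int_{\mathbb R}J_{2it}(x)\frac{t\,\mathfrak h(t)}{\cosh\pi t}\,dt .$$
Insert $J_{2it}(x)-J_{-2it}(x)=-\frac{2i}\pi\sinh(\pi t)\int_{\mathbb R}\cos(x\cosh v)\cos(2tv)\,dv$.

Put $g(v)=\int H(\kappa/K)\cos(4\pi\kappa v)\,d\kappa/K$, so that $g^{(j)}(v)\ll K^j(1+K|v|)^{-A}$. Up to negligible errors, the diagonal term is $\int H$ in both cases, and $\mathcal J(x)$ equals
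$$-2\int_{-1}^1\sin(x\cos v)g(v)\,dv\quad\text{or}\quad2\int_{-1}^1\cos(x\cosh v)g(v)\,dv$$
respectively. Replace $\cos v$ or $\cosh v$ by $1\mp v^2/2$, and extend the integral to $\mathbb R$. The Fresnel integral gives $J_H(x/4\pi)$.

The error in the replacement is an integral of $e^{\mp ixv^2/2}$ against a function with $L^1$-norm $O(xK^{-5})$ and total variation $O(xK^{-4})$. By the second derivative test it is $O(\min(xK^{-5},x^{1/2}K^{-4}))$.

For $x\le1$ both $\mathcal J(x)$ and $J_H(x/4\pi)$ are also $O(K^{O(1)}x^{3/4})$. For $\mathcal F^-$ this is seen by moving the contour to $\Im t=-\frac38$. Thus $\mathcal J(x)-J_H(x/4\pi)\ll K^{-4}x^{1/2+\varepsilon}$ for all $x>0$. Weil's bound completes the proof. ∎

For a matrix of determinant one with $a,d>0$, put $r=\frac12\log(d/a)$ and
$$\Psi_H\begin{pmatrix}a&b\\c&d\end{pmatrix}=\iint H\Big(\frac\kappa K\Big)w(z+r+u_3)\,w(z-r+u_4)\,e\big(\kappa(\pm ce^{-z}-be^z)\big)\,dz\,\frac{d\kappa}K .$$
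Put $\Psi_H=0$ for all other matrices. The integral is a Fourier transform in the variables $\kappa e^{z}$ and $\kappa e^{-z}$, so
$$\Psi_H\ll(1+T|b|+K^2|c|/T)^{-A}.\tag{3.1}$$
Also put
$$D_\kappa(n)=\sum_{ad=n}\Bigg[\sum_{l\ge1}\frac{w_3(la)w_4(ld)}l+\Big(\sum_{l\ge1}-\int_0^\infty dl\Big)\frac{w(\log\frac{la}\kappa-u_3)\,w(\log\frac{ld}\kappa-u_4)}l\Bigg].$$
The next lemma is a smoothed asymptotic form of the second moment formulas of Kuznetsov and Motohashi.

**Lemma 5.** *For a weight $H$ and $n\le K^{O(1)}$,*
$$\Big\langle\frac{\lambda_f(n)}{\sqrt n}A_f(u_3)A_f(u_4)\Big\rangle^*_H=\frac1n\int H\Big(\frac\kappa K\Big)D_\kappa(n)\frac{d\kappa}K+\frac1n\sum_{\substack{M\in M_2(\mathbb Z)\\ \det M=n,\ bc\ne0}}\Psi_H\Big(\frac M{\sqrt n}\Big)+O(\Delta),$$
*where $\Delta=K^{-4+\varepsilon}(1+Tn^{-1/2}+T^{3/2}n^{-1/4})$.*

*Proof.* Open $A_f(u_3)$ and $A_f(u_4)$ as sums over $m$ and $m'$. Combine $\lambda_f(m)\lambda_f(n)$ by the Hecke relation and apply Lemma 4. Its error term contributes $O(K^{-4+\varepsilon}T^{3/2}n^{-1/4})$, and its diagonal gives the first part of $D_\kappa(n)$.

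In the remaining terms use the identity
$$\sum_{l\mid(m,n,c)}l\,S(mn/l^2,m';c/l)=\sum_{\substack{a,d\bmod c\\ad\equiv n}}e\Big(-\frac{am+dm'}c\Big),$$
which follows by sorting the right side according to $(d,c)$. Apply Poisson summation in $m,m'$, and substitute $m=\tau e^x$, $m'=\tau e^{-x}$. With $y=\tau\sqrt n/c$, we obtain
$$\Re\sum_{c\ge1}\sum_{\substack{a,d\in\mathbb Z\\ad\equiv n\ (c)}}\frac{2\sqrt2}{c\sqrt n}\iint\frac{V(\tau,x)}{\sqrt y}\,e\Big(\frac18+\frac\tau c\big(2\sqrt n-ae^x-de^{-x}\big)\Big)d\tau\,dx,\tag{3.2}$$
where
$$V(\tau,x)=\int H(\kappa/K)\,w_3(\tau e^x)\,w_4(\tau e^{-x})\,e(\pm\kappa^2/y)\,\frac{d\kappa}K .$$

All derivatives of $V$ in $(\log\tau,x)$ are $O((1+K^2/y)^{-A})$ and have Gaussian decay away from the point $(\log T,\frac{u_4-u_3}2)$. Before applying Poisson summation we may therefore restrict to $c\le K^{-2+\varepsilon}T\sqrt n$. We may also restrict smoothly to $O(\log^2K)$ unit boxes in $(\log\tau,x)$, with $\tau=TK^{O(\varepsilon)}$. Then $y\gg K^{2-\varepsilon}$.

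On one such box let $Y$ be the size of $\tau(|a|e^x+|d|e^{-x})/c$. If $Y$ is at most a small constant times $y$, integration by parts in $\tau$ shows that the integral is negligible. Otherwise, integration by parts in $x$ saves $Y^{-A}$, unless $ad>0$ and $r=\frac12\log(d/a)$ lies within $O(1)$ of the box.

In that last case we apply stationary phase [BKY, Proposition 8.2]. For $a,d>0$ and $y'=\tau\sqrt{ad}/c$ it gives
$$\int V(\tau,x)\,e(-2y'\cosh(x-r))\,dx=\frac{e(-2y'-\frac18)}{\sqrt{2y'}}\Big(V(\tau,r)+\frac{V_1(\tau)}{y'}\Big)+O(Y^{-A}),$$
where $V_1$ has bounded derivatives in $\log\tau$. For $a,d<0$ the phase has the opposite sign.

The $\tau$-integral now has a linear phase. Write $ad=n+bc$. Integrating by parts, we discard at negligible total cost all terms except those with $a,d>0$ and $T|\sqrt{ad}-\sqrt n|/c\le K^\varepsilon$. For these terms
$$\sqrt{ad}=\sqrt n\,(1+O(K^{-2+\varepsilon})),\qquad|b|\ll\frac{K^\varepsilon\sqrt n}T,\qquad2(y-y')=-\frac{\tau b}{\sqrt n}+O(K^{-2+\varepsilon}).$$
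After the substitution $\tau=\kappa e^z$, each such term of (3.2) is $\frac2n\Re\,\Psi_H(M/\sqrt n)+O(K^{-2+\varepsilon}/n)$.

By the divisor bound there are $O(K^{-2+\varepsilon}(n+T\sqrt n))$ such terms, so these errors total $O(\Delta)$. By (3.1) we may restore the full range of $b$ and $c$. The map $(b,c)\mapsto(-b,-c)$ turns $2\Re\sum_{c\ge1}$ into $\sum_{c\neq0}$.

Finally, in the terms with $b=0$, substitute $l=\kappa e^{-z}/\sqrt n$ and apply Poisson summation in $c$. This gives the second part of $D_\kappa(n)$. ∎

Now open $A_f(u_1)$, $A_f(u_2)$ and $A_f(u_5)$ as sums over $n_1$, $n_2$ and $q$. Write
$$\frac{\lambda_f(n_1)\lambda_f(n_2)\lambda_f(q)}{\sqrt{n_1n_2q}}=\sum_n\mathfrak c(n_1,n_2,q;n)\frac{\lambda_f(n)}{\sqrt n}.$$
The coefficient $\mathfrak c\ge0$ is supported on $n=n_1n_2q/l^2$, where it is $O((n_1n_2q)^\varepsilon/l)$.

Apply Lemma 5 with $H(\kappa/K)=h(\kappa/K)w_1(n_1)w_2(n_2)w_5(q)$. Terms with $n_i>K^\varepsilon N_i$ or $q>K^\varepsilon Q$ are negligible. With $X=N_1N_2Q$, the errors total
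$$\ll K^{-4+\varepsilon}(X+TX^{1/2}+T^{3/2}X^{3/4})\ll K^{-1/4+\varepsilon}.$$
Therefore
$$\mathcal M(K;u)=D+\mathcal R+O(K^{-1/5}),\tag{3.3}$$
where
$$D=\sum_{n_1,n_2,q,n}\frac{\mathfrak c}n\int H\Big(\frac\kappa K\Big)D_\kappa(n)\frac{d\kappa}K,\qquad\mathcal R=\sum_{n_1,n_2,q,n}\frac{\mathfrak c}n\sum_{\substack{\det M=n\\bc\ne0}}\Psi_H\Big(\frac M{\sqrt n}\Big).$$

## 4. The sum $\mathcal R$ as a matrix coefficient

Let $G=SL_2(\mathbb R)$, with Haar measure $dg=2|b|^{-1}da\,db\,dd$. It acts on row vectors on the right. For $\mathbf v=(v_1,\dots,v_4)\in(\mathbb R^2)^4$ put $p_{ij}=\det(v_i,v_j)$. Then
$$p_{14}p_{32}+p_{13}p_{24}=p_{12}p_{34}.\tag{4.1}$$
Let $\Lambda_N=N^{1/2}\mathbb Z\times N^{-1/2}\mathbb Z$. This lattice has covolume one and is stable under $\Gamma_0(N)$.

The coefficients $\mathfrak c$ are also the structure constants for composing the normalised Hecke correspondences. So for any function $\Phi$ on $G$ for which the sums converge absolutely,
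$$\sum_n\frac{\mathfrak c(n_1,n_2,q;n)}n\sum_{\det M=n}\Phi\Big(\frac M{\sqrt n}\Big)=\frac1{n_1n_2q}\sum_{(M_1,M_0,M_2)}\Phi\Big(\frac{M_1M_0M_2}{\sqrt{n_1n_2q}}\Big).\tag{4.2}$$
Here the integer matrices $M_1,M_0,M_2$ have determinants $n_1,q,n_2$. They are taken modulo $(M_1\gamma,\gamma^{-1}M_0\gamma',\gamma'^{-1}M_2)$ with $\gamma,\gamma'\in\Gamma$.

We may take $M_0=j\,\mathrm{diag}(N,1)$ with $q=j^2N$. The remaining equivalence is then by $\gamma'\in\Gamma_0(N)$. Let $v_1,v_2\in\Lambda_N$ be the rows of $M_1M_0/\sqrt q$, and let $v_3,v_4\in\Lambda_1$ be the rows of the adjugate of $M_2$. Then $p_{12}=n_1$, $p_{34}=n_2$, and the argument of $\Phi$ is
$$\frac1{\sqrt{p_{12}p_{34}}}\begin{pmatrix}p_{14}&-p_{13}\\p_{24}&p_{32}\end{pmatrix}.$$

When $p_{12},p_{34},p_{14},p_{32}>0$, put $r=\frac12\log(p_{32}/p_{14})$ and
$$\mathcal K_\kappa(\mathbf v)=\frac{w(\log\frac{p_{12}}\kappa)\,w(\log\frac{p_{34}}\kappa)}{p_{12}p_{34}}\int w(z+r)\,w(z-r)\,e\Big(\frac{\kappa(p_{13}e^z\pm p_{24}e^{-z})}{\sqrt{p_{12}p_{34}}}\Big)dz .$$
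Put $\mathcal K_\kappa(\mathbf v)=0$ otherwise. Set $H_q(x)=h(x)\,w(\log(q/xQ))$ and
$$R_1=e^{-(u_1-u_3)/2},\quad R_2=e^{-(u_1+u_3)/2},\quad R_3=e^{-(u_2-u_4)/2},\quad R_4=e^{-(u_2+u_4)/2}.$$
By (2.3), each $R_i\ll1$. Using (4.2) and translating $z$ by $(u_3+u_4)/2$, we get
$$\mathcal R=\sum_{j,N\ge1}\frac1{j^2N\prod_iR_i}\sum_{\substack{\mathbf v\in(\Lambda_N^2\times\Lambda_1^2)/\Gamma_0(N)\\p_{13}p_{24}\ne0}}\int H_{j^2N}\Big(\frac\kappa K\Big)\mathcal K_\kappa\Big(\frac{v_1}{R_1},\dots,\frac{v_4}{R_4}\Big)\frac{d\kappa}K .\tag{4.3}$$

We next separate the pair $(v_1,v_3)$ from the pair $(v_2,v_4)$. Let $\rho(y)=y^{-1}e^{-2\pi\log^2y}$ for $y>0$, and $\rho(y)=0$ otherwise. Fix a real $\beta\in C_c^\infty(\mathbb R)$ with integral 1, and define
$$\phi\big((x,y),(x',y')\big)=\rho(y)\,\rho(y')\,\beta(x/y)\,e(x/y-x'/y').$$
Write $\phi^+=\phi$ and $\phi^-=\bar\phi$. Put
$$\sigma_\kappa=\begin{pmatrix}0&-1/\kappa\\\kappa&0\end{pmatrix},\qquad a_\mu=\begin{pmatrix}1/\mu&0\\0&\mu\end{pmatrix},\qquad I_\kappa(\mathbf v)=\int_G\phi(v_1g,v_3g)\,\phi^\pm(v_2g\sigma_\kappa,v_4g\sigma_\kappa)\,dg .$$

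For $\eta\in C_c^\infty(0,\infty)$ let
$$(\eta\star\phi^\pm)(v,v')=\int\eta(\mu)\,\phi^\pm(va_\mu,v'a_\mu)\,\frac{d\mu}\mu .$$
On the support of this function $x/y$ is bounded. Integration by parts in $\mu$ shows that the function and all its derivatives are
$$\ll(y+1/y+y'+1/y'+|x'/y'|)^{-A}.\tag{4.4}$$
In particular it is a Schwartz function on $\mathbb R^4$.

Fix $\eta_0\ge0$ in $C_c^\infty(0,\infty)$ with $\int\eta_0\,d\mu/\mu=1$, and put $\eta_t(\mu)=\eta_0(\mu)\mu^{-it}$. The constants in (4.4) for $\eta_t$ grow polynomially in $t$. For a weight $H$ write $xH(x)=\int_{\mathbb R}\tilde H(t)x^{it}dt$. Since $a_\mu^{-1}\sigma_\lambda a_{\mu'}=\sigma_{\lambda/\mu\mu'}$, we have
$$\begin{aligned}\int H\Big(\frac\kappa K\Big)I_\kappa(\mathbf v)\frac{d\kappa}K=\int_{\mathbb R}\tilde H(t)\int_{\lambda\asymp K}\Big(\frac\lambda K\Big)^{it}\int_G&(\eta_t\star\phi)(v_1g,v_3g)\\ &\times(\eta_t\star\phi^\pm)(v_2g\sigma_\lambda,v_4g\sigma_\lambda)\,dg\,\frac{d\lambda}\lambda\,dt .\end{aligned}\tag{4.5}$$
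Here $\lambda/K$ runs over a sufficiently large fixed compact interval in $(0,\infty)$.

**Lemma 6.** *Let $\mathcal B$ be the set of $\mathbf v$ with $|p_{13}|,|p_{24}|\le K^\varepsilon$ and $p_{12},p_{34},p_{14},p_{32}\in[K^{1-\varepsilon},K^{1+\varepsilon}]$. For a weight $H$,*
$$\int H\Big(\frac\kappa K\Big)\big(\mathcal K_\kappa(\mathbf v)-I_\kappa(\mathbf v)\big)\frac{d\kappa}K\ll K^{-4+O(\varepsilon)}\,1_{\mathcal B}(\mathbf v)+K^{-A}(1+\max|p_{ij}|)^{-A}.$$

*Proof.* Write $v_ig=y_i(s_i,1)$ for $i=1,3$, and $v_jg\sigma_\kappa=y_j(s_j,1)$ for $j=2,4$. For these $i,j$,
$$p_{ij}=\kappa y_iy_j(1+s_is_j/\kappa^2),\qquad p_{13}=y_1y_3(s_1-s_3),\qquad p_{24}=y_2y_4(s_2-s_4).\tag{4.6}$$
Since $s_1$ and $s_2$ are bounded, $I_\kappa=0$ unless $p_{12}>0$. In that case $(s_1,s_2,y_1)$ are coordinates on the support of the integrand, and
$$dg=2\kappa^{-2}(1+s_1s_2/\kappa^2)^{-2}\,ds_1\,ds_2\,\frac{dy_1}{y_1}.\tag{4.7}$$

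Suppose first that $\mathbf v\notin\mathcal B$. Use these coordinates in (4.5), with $\lambda$ in place of $\kappa$, and let $X=\max_i(y_i,1/y_i,|s_i|)$. By (4.6), $X\ge K^{\varepsilon/4}$ and $\max|p_{ij}|\ll KX^4$. So (4.4) gives the required bound for the integral of $I_\kappa$. For the integral of $\mathcal K_\kappa$, the bound follows from the Gaussian factors, the Fourier decay as in (3.1), and (4.1).

Now let $\mathbf v\in\mathcal B$ and fix $\kappa$. In $\mathcal K_\kappa$ substitute $z+r=\log(p_{12}/\kappa y_1^2)$, so that $|dz|=2\,dy_1/y_1$. In both integrals the range $|\log y_1|>\varepsilon\log K$ is negligible.

In the remaining range, the relations $p_{12}v_3=p_{32}v_1+p_{13}v_2$ and $p_{12}v_4=p_{14}v_2-p_{24}v_1$ give
$$p_{12}y_3=p_{32}y_1+p_{13}s_2y_2/\kappa,\qquad p_{12}y_4=p_{14}y_2+p_{24}s_1y_1/\kappa .$$
Hence all $y_i$, $1/y_i$ and $s_i$ are $O(K^{O(\varepsilon)})$. By (4.6), the following identities hold up to additive errors $O(K^{-2+O(\varepsilon)})$:
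$$\log\frac{p_{12}}\kappa=\log y_1y_2,\quad\log\frac{p_{34}}\kappa=\log y_3y_4,\quad z+r=\log\frac{y_2}{y_1},\quad z-r=\log\frac{y_4}{y_3},$$
$$\frac{\kappa(p_{13}e^z\pm p_{24}e^{-z})}{\sqrt{p_{12}p_{34}}}=(s_1-s_3)\pm(s_2-s_4).$$

The Gaussian satisfies $w(a+b)w(a-b)=e^{-2\pi(a^2+b^2)}$. So the full integrand of $\mathcal K_\kappa$ equals
$$\kappa^{-2}\prod_{i=1}^4\rho(y_i)\;e\big((s_1-s_3)\pm(s_2-s_4)\big)+O(K^{-4+O(\varepsilon)}).$$
Integrate against $\beta(s_1)\beta(s_2)\,ds_1\,ds_2\,dz$ and compare with (4.7). ∎

We replace $\mathcal K_\kappa$ by $I_\kappa$ in (4.3). There are $(NX)^{O(1)}$ orbits with $p_{12}>0$ and $\max|p_{ij}|\le X$, so the second error term of Lemma 6 contributes negligibly.

Consider a quadruple whose rescaling lies in $\mathcal B$. It has $n_1,n_2\ll K^{1+\varepsilon}$ and $K^{-4}/\prod R_i\ll K^{-2+\varepsilon}/(n_1n_2)$. In (4.2) it corresponds to a matrix $M$ with $0<|bc|\le K^{-2+\varepsilon}n$. There are $O(K^{-2+\varepsilon}n)$ such matrices of determinant $n$. Reading (4.2) backwards, the total error is
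$$\ll\sum_{n_1,n_2,q\ll K^{1+\varepsilon}}K^{-4+\varepsilon}\ll K^{-1+\varepsilon}.$$

Give $Y_N=\Gamma_0(N)\backslash G$ the measure $dg/N$. For a Schwartz function $\psi$ on $\mathbb R^4$, define the Poincaré series
$$F_{R,R'}[\psi](g)=\frac1{RR'}\sum_{\substack{v\in\Lambda_N,\ v'\in\Lambda_1\\\det(v,v')\ne0}}\psi\Big(\frac{vg}R,\frac{v'g}{R'}\Big)$$
on $Y_N$. Inserting (4.5) and folding the integral over $G$ gives
$$\begin{aligned}\mathcal R=\sum_{j,N}\frac1{j^2}\int_{\mathbb R}\tilde H_{j^2N}(t)\int_{\lambda\asymp K}\Big(\frac\lambda K\Big)^{it}\int_{Y_N}&F_{R_1,R_3}[\eta_t\star\phi](g)\\ &\times F_{R_2,R_4}[\eta_t\star\phi^\pm](g\sigma_\lambda)\,\frac{dg}N\,\frac{d\lambda}\lambda\,dt+O(K^{-1+\varepsilon}).\end{aligned}\tag{4.8}$$
The proof of the next lemma shows that all of this converges absolutely.

## 5. Spectral expansion

Put $\mathfrak s(N)=\sum_{d\mid N}d^{-1/2}$. For a function $F$ on $Y_N$ let $\mathcal S(F)^2=\|F\|^2+\|\partial F\|^2$, where $\partial$ generates the Lie algebra of $SO(2)$.

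**Lemma 7.** *For $0<R,R'\ll1$,*
$$\mathcal S(F_{R,R'}[\psi])^2\ll\mathfrak s(N)\log^2(2N),$$
*with a constant controlled by finitely many Schwartz seminorms of $\psi$. For fixed $N$ and $\psi$, the left side tends to zero as $RR'\to0$.*

*Proof.* Let $n(g;s,s')$ be the number of linearly independent pairs $(v,v')\in\Lambda_N\times\Lambda_1$ with $|vg|\le s$ and $|v'g|\le s'$, in the Euclidean norm. Such a pair has determinant $b/\sqrt N$ with $b$ a nonzero integer. So $n(g;s,s')=0$ if $ss'<N^{-1/2}$. We claim that
$$\int_{Y_N}n(g;s,s')\frac{dg}N\ll\mathfrak s(N)(ss')^2.\tag{5.1}$$

Consider integral pairs of determinant $b$ whose first vector has content $m\mid b$. They form $|b|/m$ orbits under $\Gamma$, each with a representative whose first vector is $(0,m)$. We have $(0,m)\gamma\in N\mathbb Z\times\mathbb Z$ exactly when $\gamma\in\Gamma_0(N/(N,m))$. That group contains $\Gamma_0(N)$ with index $O((N,m)^{3/2})$.

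Hence the number of $\Gamma_0(N)$-orbits of pairs in $\Lambda_N\times\Lambda_1$ with determinant $b/\sqrt N$ is
$$\ll|b|\sum_{m\mid b}\frac{(N,m)^{3/2}}m .$$
For each such pair, the set of $g\in G$ with $|vg|\le s$ and $|v'g|\le s'$ has measure $O(ss'\sqrt N/|b|)$. It is empty unless $|b|\le ss'\sqrt N$. Summing over $b$ gives (5.1), because $\sum_m(N,m)^{3/2}m^{-2}\ll\mathfrak s(N)$.

A lattice of covolume one has $O(1+s^2)$ primitive vectors of length at most $s$. Write each vector as a multiple of a primitive one and apply Cauchy–Schwarz. This gives
$$n(g;s,s')^2\ll(1+s^2)(1+s'^2)\sum\Big(\frac{ss'}{|vg|\,|v'g|}\Big)^2,$$
where the sum is over independent primitive pairs with $|vg|\le s$ and $|v'g|\le s'$.

Split the two lengths dyadically. Since their product is at least $N^{-1/2}$, only $O(\log^2(2+Nss'))$ dyadic pairs occur. Applying (5.1) to each, we get
$$\|n(\cdot\,;s,s')\|^2\ll\mathfrak s(N)(ss')^2(1+s^2)(1+s'^2)\log^2(2+Nss').$$
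Finally,
$$|F_{R,R'}[\psi]|\ll\frac1{RR'}\sum_{i\ge0}2^{-Ai}\,n(\cdot\,;2^iR,2^iR'),$$
and $\partial F_{R,R'}[\psi]$ is a series of the same kind. Only indices with $4^iRR'\ge N^{-1/2}$ contribute. Both assertions follow. ∎

The space $L^2(Y_N)$ is the orthogonal sum of the constants $\pi_0$, a finite set $\mathcal E_N$ of complementary series representations, and a tempered representation. We choose each $\pi\in\mathcal E_N$ to be generated by a real-valued Maass form, with eigenvalue $\frac14-\theta_\pi^2$. By [Se], $0<\theta_\pi\le\frac14$. Put $\theta_{\pi_0}=\frac12$, and let $F_\pi$ denote the projection of $F$ to $\pi$.

**Lemma 8.** *For $\pi\in\mathcal E_N\cup\{\pi_0\}$ there are linear functionals $\ell_\pi$ such that*
$$\ell_\pi(\bar F)=\overline{\ell_\pi(F)},\qquad\ell_\pi(F(\cdot\,a_\mu))=\mu^{1-2\theta_\pi}\ell_\pi(F),\qquad\ell_\pi(F)\ll\theta_\pi^{-1/2}\mathcal S(F_\pi),$$
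*and such that, for $\lambda\asymp K$,*
$$\int_{Y_N}F(g)F'(g\sigma_\lambda)\frac{dg}N=\sum_{\theta_\pi\ge1/\mathcal L}\lambda^{-1+2\theta_\pi}\ell_\pi(F)\ell_\pi(F')+O\Big(\frac{\mathcal L}\lambda\,\mathcal S(F)\mathcal S(F')\Big).$$
*The constants do not depend on $N$.*

*Proof.* For the constants take $\ell_{\pi_0}(F)=\mathrm{vol}(Y_N)^{-1/2}\int_{Y_N}F$.

In a tempered representation, the matrix coefficients of unit $SO(2)$-eigenvectors are bounded by the Harish-Chandra function [CHH]. At $\sigma_\lambda$ that function is $O(\lambda^{-1}\log\lambda)$. So the tempered part lies within the error term.

Let $\pi\in\mathcal E_N$, and write $\theta=\theta_\pi$ and $\nu=-1+2\theta$. Realise $\pi$ on even functions $\varphi$ on $\mathbb R^2\setminus\{0\}$ that are homogeneous of degree $-1-2\theta$, with the real generator sent to a positive constant. This identification respects complex conjugation. The bilinear pairing becomes
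$$\theta\iint\varphi(v)\varphi'(v')|\det(v,v')|^\nu\,dv\,dv',$$
where $v=(x,y)$ and $v'=(x',y')$ run over the unit circle.

The $2m$-th harmonic has squared norm
$$\asymp\frac{\Gamma(|m|+\frac12-\theta)}{\Gamma(|m|+\frac12+\theta)}\asymp(1+|m|)^{-2\theta},$$
uniformly in $\theta$. Therefore $\|\varphi\|_\infty\ll\mathcal S(\varphi)$ on the circle. The contribution of $\pi$ to the integral in the lemma is
$$\theta\lambda^\nu\iint\varphi(v)\varphi'(v')\,|yy'+\delta xx'|^\nu\,dv\,dv',\qquad\delta=\lambda^{-2}.\tag{5.2}$$
Comparison with the spherical function bounds this by $O(\lambda^\nu\log\lambda\,\|\varphi\|_\infty\|\varphi'\|_\infty)$. That suffices when $\theta<1/\mathcal L$.

Define $\ell_\pi(\varphi)=\theta^{1/2}\int\varphi(v)|y|^\nu dv$. It has the three stated properties. The main term in the lemma is (5.2) with $\delta$ replaced by 0, and it remains to estimate the difference.

For fixed $v'$, the linear form $yy'+\delta xx'$ is $\tau=(y'^2+\delta^2x'^2)^{1/2}$ times a rotation of $\pm y$, through an angle $O(\min(1,\delta/|y'|))$. Hence
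$$\int\Big||yy'+\delta xx'|^\nu-|yy'|^\nu\Big|\,dv\ll\frac{\tau^\nu\min(1,\delta/|y'|)^{2\theta}+|y'|^\nu-\tau^\nu}\theta\ll\frac{|y'|^\nu}\theta\min\Big(1,\frac\delta{|y'|}\Big)^{2\theta}.$$
The integral of this over $v'$ is $O(\theta^{-1}\delta^{2\theta}(\theta^{-1}+\log\lambda))$. For $\theta\ge1/\mathcal L$ the difference is therefore $O(\lambda^{-1}\mathcal L\,\mathcal S(F_\pi)\mathcal S(F'_\pi))$. Sum over $\pi$ by Cauchy–Schwarz. ∎

Since $\eta\star(\eta_0\star\phi)=\eta_0\star(\eta\star\phi)$, the equivariance of $\ell_\pi$ gives numbers $U_\pi(R,R')$, independent of $\eta$, such that
$$\ell_\pi\big(F_{R,R'}[\eta\star\phi^\pm]\big)=U^\pm_\pi(R,R')\int\eta(\mu)\mu^{1-2\theta_\pi}\frac{d\mu}\mu,\qquad U_\pi^+=U_\pi,\quad U^-_\pi=\overline{U_\pi}.$$
Taking $\eta=\eta_0$, Lemmas 7 and 8 give
$$\sum_{\theta_\pi\ge1/\mathcal L}|U_\pi(R,R')|^2\ll\mathcal L\,\mathfrak s(N)\log^2(2N).\tag{5.3}$$

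Insert Lemma 8 in (4.8). The function $H_q$ and its derivatives are $O(e^{-\log^2(q/Q)})$, and
$$\sum_{j,N}j^{-2}e^{-\log^2(j^2N/Q)}\,\mathfrak s(N)\log^2(2N)\ll Q\mathcal L^2.\tag{5.4}$$
So the error terms total $O(\mathcal L^3Q/K)$. In the other terms, integrating over $t,\lambda,\mu,\mu'$ reverses the separation of variables in (4.5). With $u'=(u_1,\dots,u_4)$, we obtain
$$\mathcal R=C(u',Q)+E^\pm(K;u)+O(\mathcal L^3e^{-u_5}+K^{-1+\varepsilon}),\tag{5.5}$$
where
$$C(u',Q)=\sum_{j,N}\frac1{j^2}\int H_{j^2N}(x)\,dx\ U_{\pi_0}(R_1,R_3)\,U^\pm_{\pi_0}(R_2,R_4),$$
$$E^\pm(K;u)=\sum_{j,N}\frac1{j^2}\int H_{j^2N}(x)\sum_{\substack{\pi\in\mathcal E_N\\\theta_\pi\ge1/\mathcal L}}(xK)^{-1+2\theta_\pi}\,U_\pi(R_1,R_3)\,U^\pm_\pi(R_2,R_4)\,dx .$$
By (5.3), (5.4) and $\theta_\pi\le\frac14$,
$$E^\pm(K;u)\ll\mathcal L^3K^{1/2}e^{-u_5}.\tag{5.6}$$

We need two properties of $C$.

First, the integral $\int_G\psi(vg/R,v'g/R')\,dg$ depends only on $\det(v,v')/RR'$. By unfolding, $U_{\pi_0}(R,R')$ depends on $R,R'$ only through $RR'$. So $C$ depends on $u'$ only through $u_1+u_2$ and $u_3+u_4$.

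Second, by Lemma 7 and dominated convergence, $C((s,s,0,0),Q)\to0$ as $s\to\infty$.

## 6. The main terms

**Proposition 9.** *Under (2.3),*
$$\mathcal M(K;u)-\mathcal M^\circ(K;u)=E^\pm(K;u)+O\big(\mathcal L^3e^{-u_5/20}+K^{-1/30}\big).$$

*Proof.* In the definition of $\mathcal M^\circ$, move the contours to
$$0<\Re\alpha_3<\Re\alpha_4<\Re\alpha_1<\Re\alpha_2<\Re\alpha_5,$$
with all real parts and gaps of size $1/\mathcal L$. Put $\kappa=xK$, and separate the sixteen terms $\omega$ of $\mathcal P$.

As long as the real parts stay positive, a pole is crossed only when their order changes. We use the bound $\zeta(1+s)\ll(1+|s|)^2/|s|$. Call a factor $\zeta(1+s)$ *singular* if $\Re s=O(1/\mathcal L)$ on the contour.

*(i) The terms with $\omega_1=\omega_2=\omega_5=1$.* The Hecke relations give
$$Z(\alpha)=\zeta(1+\alpha_3+\alpha_4)\sum_{n_1,n_2,q,n}\frac{\mathfrak c(n_1,n_2,q;n)}{n_1^{\alpha_1}n_2^{\alpha_2}q^{\alpha_5}\,n}\sum_{ad=n}a^{-\alpha_3}d^{-\alpha_4}.$$
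Since $n\le n_1n_2q$, the series converges absolutely when $\Re\alpha_1,\Re\alpha_2,\Re\alpha_5>\max(|\Re\alpha_3|,|\Re\alpha_4|)$.

By Mellin inversion, the term $\omega_3=\omega_4=1$ gives the contribution of the first part of $D_\kappa(n)$ to $D$. For $\omega_3=\omega_4=-1$, negate $\alpha_3$ and $\alpha_4$, and move across the pole at $\alpha_3+\alpha_4=0$. This gives the second part, the residue supplying the integral over $l$. These two terms therefore add up to exactly $D$.

*(ii) The terms with $\omega_5=-1$.* Move $\alpha_5$ to the right by $\frac1{20}$. The result is $O(K^{-1/20}\mathcal L^{10})$.

*(iii) The terms with $\omega_5=1$ and $\omega_2=-1$.* Move $\alpha_2$ and $\alpha_5$ together to the right by $\frac1{20}$. This gains a factor $e^{-(u_2+u_5)/20}\ll e^{-u_5/20}$.

There are four singular factors: one for the pair $\{2,5\}$, and three for the pairs in $\{1,3,4\}$. Their arguments are linearly independent forms. So the integral is $O(e^{-u_5/20}(\log\mathcal L)^4)$.

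*(iv) The terms with $\omega_5=\omega_2=1$ and $\omega_1=-1$.* Here $\omega_3=-\omega_4$. Move $\alpha_1$ just past $\alpha_2$. The new integral is bounded as in (iii), and we are left with the residue at $\alpha_1=\alpha_2$.

If $\omega_4=-1$, move $\alpha_4,\alpha_2,\alpha_5$ in this residue together to the right by $\frac1{20}$. This gains $e^{-(u_1+u_2+u_4+u_5)/20}\ll e^{-u_5/20}$ and leaves three singular factors. The result is $O(\mathcal L^3e^{-u_5/20})$.

If $\omega_3=-1$, first move $\alpha_3$ just past $\alpha_4$, and bound the new integral in the same way. What remains is the double residue at $\alpha_1=\alpha_2$, $\alpha_3=\alpha_4$. It has the form
$$C^\circ(u',Q)=\int h(x)\iiint e^{-(u_1+u_2)\alpha_2-(u_3+u_4)\alpha_4}(xQ)^{\alpha_5}\,Z^*(\alpha_2,\alpha_4,\alpha_5)\,d\alpha_2\,d\alpha_4\,d\alpha_5\,dx .$$
Here $Z^*$ is a fixed function, holomorphic and rapidly decaying in $0<\Re\alpha_4<\Re\alpha_2<\Re\alpha_5<\frac1{10}$. Thus $C^\circ$ depends only on $u'$ and $Q$, and it has the two properties noted above for $C$.

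Put $m=C-C^\circ$. Combining (i)–(iv) with (3.3) and (5.5) gives
$$\mathcal M-\mathcal M^\circ=m(u',Q)+E^\pm(K;u)+O\big(\mathcal L^3e^{-u_5/20}+K^{-1/30}\big).\tag{6.1}$$

It remains to show that $m=0$. Fix any $u'\in\mathbb R^4$ and $Q>0$. Take $u_5=\log(K/Q)$ and $\mathcal L=\log K$, and let $K\to\infty$. Condition (2.3) holds for a suitable fixed $B$. By (5.6) and (6.1),
$$m(u',Q)=\lim_{K\to\infty}(\mathcal M-\mathcal M^\circ)\big(K;u',\log(K/Q)\big).$$

By (2.1), $m$ is therefore $W_4$-invariant in $u'$. It is also invariant under translation along $(1,-1,0,0)$. The $W_4$-orbit of this vector spans $\mathbb R^4$, so $m$ is constant in $u'$. Since it tends to zero along $u'=(s,s,0,0)$, it vanishes. ∎

## 7. The exceptional spectrum

We now remove the factor $K^{1/2}$ from (5.6). Fix $K$, and put $\mathcal L=\log K$. Fix $h_0\in C_c^\infty(0,\infty)$ with $h_0\ge|h|$. For $0\le r,r'\le40\mathcal L$ define
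$$\Omega(X,v)=\sum_{j,N}\frac1{j^2}\int h_0(x)\,w\Big(\log\frac{j^2N}{xX}+v\Big)\sum_{\substack{\pi\in\mathcal E_N\\\theta_\pi\ge1/\mathcal L}}(xX)^{-1+2\theta_\pi}\big|U_\pi(e^{-r/2},e^{-r'/2})\big|^2dx .$$
This is exactly the exceptional term $E^-(X;r,r',0,0,v)$ for the Maass family with weight $h_0$. Indeed, at that point $R_1=R_2=e^{-r/2}$ and $R_3=R_4=e^{-r'/2}$.

**Lemma 10.** *Uniformly in $r,r'$ and in $0\le v\le20\mathcal L$,*
$$\Omega(K,v)\ll\mathcal L^3(e^{-v/2}+K^{-1/4}).$$

*Proof.* Every term of $\Omega$ is nonnegative, and $\theta_\pi\le\frac14$. Hence
$$\Omega(Xe^s,v+s)\le e^{-s/2}\,\Omega(X,v)\qquad(s\ge0).\tag{7.1}$$

Let $K^{1/5}\le X\le K$. Apply Proposition 9 to $\mathcal F^-$ and $h_0$, with $X$ in place of $K$, with $B=200$, and with our fixed $\mathcal L$. The points $(r,r',0,0,1)$ and $(r,r',0,0,-1)$ are $W_5$-equivalent, by changing the signs of the last two coordinates. So (2.1) and the invariance of $\mathcal M^\circ$ give
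$$\Omega(X,-1)=\Omega(X,1)+O(\mathcal L^3).\tag{7.2}$$

For $K^{1/4}\le X\le K$, we apply (7.1), then (7.2), then (7.1) again:
$$\Omega(X,0)\le e^{-1/2}\,\Omega(X/e,-1)=e^{-1/2}\,\Omega(X/e,1)+O(\mathcal L^3)\le e^{-1}\,\Omega(X/e^2,0)+O(\mathcal L^3).$$
Iterate until the first argument reaches some $X_1\in[e^{-2}K^{1/4},K^{1/4})$. The error terms form a convergent geometric series. By (5.6), $\Omega(X_1,0)\ll\mathcal L^3X_1^{1/2}$. Hence
$$\Omega(X,0)\ll\mathcal L^3+(X_1/X)^{1/2}\,\mathcal L^3X_1^{1/2}\ll\mathcal L^3(1+K^{1/4}X^{-1/2}).$$

For $v\le\frac34\mathcal L$ the lemma now follows from $\Omega(K,v)\le e^{-v/2}\,\Omega(Ke^{-v},0)$. For $v\ge\frac34\mathcal L$ it follows directly from (5.6). ∎

*Proof of Proposition 3.* Let $u$ satisfy (2.2), so that $|u|=u_5$. For either family $|U_\pi^\pm|=|U_\pi|$. By Cauchy–Schwarz, $|E^\pm(K;u)|$ is at most the geometric mean of the values of $\Omega(K,u_5)$ at
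$$(r,r')=(u_1-u_3,\ u_2-u_4)\qquad\text{and}\qquad(r,r')=(u_1+u_3,\ u_2+u_4).$$
Both pairs lie in $[0,40\mathcal L]^2$. Lemma 10 and Proposition 9 therefore give
$$\mathcal M(K;u)-\mathcal M^\circ(K;u)\ll\mathcal L^3e^{-|u|/20}+K^{-1/30}\ll\mathcal L^3e^{-|u|/600},$$
since $|u|\le20\mathcal L$. This proves Proposition 3, and with it Theorem 1. ∎
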